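\documentclass[12pt,leqno]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\HH{{\mathfrak H}}
\def\ee{{\mathfrak e}}
\def\M{{\mathcal M}}
\def\T{{\mathcal T}}
\def\B{{\mathcal B}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{df}[theorem]{Definition}

\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\title[Special cycles in integral cohomology]{
Modularity of special cycles in the integral cohomology
of orthogonal groups of arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the special cycles attached to an even lattice of arbitrary
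signature satisfy the linear relations of Fourier coefficients of modular
forms in integral cohomology, torsion included, after multiplication by $12$.
The constant $12$ is best possible.
The corresponding statement with complex coefficients is the theorem of
Kudla and Millson in genus one.
It follows that, in rank at least five and away from $6$ and the discriminant,
the intersection numbers of special cycles with any cycle modulo $M$ are the
coefficients of a modular form modulo $M$, whether or not that cycle lifts to
characteristic zero.
The proof uses a Tits building, a congruence with Jacobi forms,
and a trace over torsion points.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

In this paper we extend the theorem of Kudla and Millson on special cycles
to cohomology with \textit{integer coefficients}.

Let $(L,Q)$ be an even lattice of signature $(r,s)$ with $s\geq 1$, and let $L'$
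be its dual lattice. We put $N:=|L'/L|$ and $k:=(r+s)/2$.
Let $D$ be the symmetric space of negative definite $s$-planes in $L\otimes\R$.
Let $\Gamma_L$ be the group of isometries of $L$ which act trivially on $L'/L$ and
preserve the orientation of these planes, and let $\Gamma$ be any subgroup of $\Gamma_L$.
For $\mu\in L'/L$ and $m>0$, the vectors $x\in\mu+L$ with $Q(x)=m$ define a totally
geodesic cycle of codimension $s$ in $\Gamma\backslash D$ and a class
\[
  Z(m,\mu)\in H^s(\Gamma,\Z).
\]
The class $Z(0,0)$ is an Euler class, and $Z(0,\mu)=0$ for $\mu\neq0$
(see \S\ref{ss:cycles}).
Kudla and Millson~\cite{KM} proved that the image of
\[
  Z(\tau):=\sum_{\mu\in L'/L}\ \sum_{m\geq0} Z(m,\mu)\,q^m\ee_\mu
\]
in cohomology with complex coefficients is a holomorphic modular form of weight $k$
for the Weil representation $\rho_L$.
By a criterion of Borcherds~\cite{Bo99} this means that, for every weakly holomorphic
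form $f=\sum c_f(m,\mu)q^m\ee_\mu$ of weight $2-k$ for $\overline{\rho}_L$ with integer
coefficients, the class
\[
  Z(f):=\sum_{\mu\in L'/L}\ \sum_{m\geq0} c_f(-m,\mu)\,Z(m,\mu)
\]
is a torsion element of $H^s(\Gamma,\Z)$.

The proof in~\cite{KM} uses differential forms, so it gives no information on the
order of $Z(f)$. For the same reason it says nothing about the intersection numbers
of special cycles with a cycle modulo $M$ which does not lift to characteristic zero.
Such cycles come from torsion in the homology of $\Gamma$, and this torsion can be very large
(cf.~\cite{BV}).
If $s=2$, then Borcherds products~\cite{Bo98,Bo99} express $Z(f)$ through a
multiplier system of finite order.
For general $s$ the space $D$ has no complex structure, and we know of no earlier
modularity statement which takes torsion into account.

Our main result is the following.

\begin{theorem}\label{th:main}
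Let $L$ and $\Gamma$ be as above. For every weakly holomorphic modular form $f$ of weight
$2-k$ for $\overline{\rho}_L$ whose Fourier coefficients are integers, we have
\[
  12\sum_{\mu\in L'/L}\ \sum_{m\geq0} c_f(-m,\mu)\,Z(m,\mu)=0
  \qquad\mbox{in } H^s(\Gamma,\Z).
\]
The constant $12$ cannot be replaced by a smaller positive integer.
\end{theorem}

No prime is inverted here, not even those which divide $N$.
In terms of the generating series we obtain the next statement.
Let $\M_k$ be the $\Z$-module of holomorphic modular forms of weight $k$ for $\rho_L$
with integer coefficients.

\begin{theorem}\label{th:series}
If $r+s\geq5$, then
$24\,Z(\tau)\in \M_k\otimes H^s(\Gamma,\Z[1/N])$.
\end{theorem}

\begin{cor}\label{cor:modM}
We assume $r+s\geq5$.
\begin{enumerate}
\item Let $M$ be coprime to $6N$ and let $C\in H_s(\Gamma,\Z/M\Z)$. Then
$\sum\langle Z(m,\mu),C\rangle q^m\ee_\mu$ is the reduction modulo $M$ of a form in $\M_k$.
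\item The submodule of $H^s(\Gamma,\Z[1/6N])$ spanned by all $Z(m,\mu)$ is spanned by those
with $m\leq k/12$, and it is a quotient of $\Hom(\M_k,\Z[1/6N])$.
In particular it is torsion-free whenever its rank equals the rank of $\M_k$.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:borcherds}
Let $s=2$ and $r\geq3$, and let $f$ be as in Theorem~\ref{th:main}.
Then the character of $\Gamma_L$ attached to the Borcherds product of $2f$ has order
dividing $12$.
\end{cor}

Since $\Gamma$ is an arbitrary subgroup, these results also apply to unitary groups and,
by taking the trace form, to the restriction to the diagonal of the generating series
over a totally real field. This includes closed arithmetic hyperbolic manifolds
defined by quadratic forms.
We treat only the series of genus one. The Siegel modular series of~\cite{KM}
are not considered.

The key step is a congruence with Jacobi forms (Proposition~\ref{prop:jacobi}).
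We add a positive definite space to $L\otimes\Q$, and we replace a given cycle modulo $M$ by
a sum of cubes whose faces lie at rational boundary components of the larger
orthogonal group. The theta series of such a cube is a meromorphic Jacobi form with
integer coefficients, although the cube is not a cycle.
The number $12$ appears at the end as the greatest common divisor of the numbers
$(p^2-1)/2$ for large primes $p$.
The theorem of Kudla and Millson is not used.

Several ingredients come from earlier work.
Adding a positive definite lattice is the embedding trick of Borcherds~\cite[\S8]{Bo98}.
Theta series with isotropic walls are due to Kronecker, G\"ottsche--Zagier~\cite{GZ} and
Zwegers~\cite{Zw}, and their products were studied by Raum~\cite{Ra}.
Funke and Kudla~\cite{FK} related products of sign functions to intersection numbers with cubes.
For $\mathrm{GL}_n$, Bergeron, Charollois and Garc\'{\i}a~\cite{BCG} constructed cocycles from
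the Tits building and products of Kronecker functions.
In signature $(1,1)$ and characteristic zero our congruence is an identity of the kind found
by Kac and Peterson~\cite{KP} for Hecke's indefinite theta series.
Special cycles are treated as classes in group cohomology in~\cite{DGL,Ge},
and related differential characters on hyperbolic manifolds are studied in~\cite{Ch}.
We refer to~\cite{GT} for a survey of modularity with rational coefficients.

\medskip

The sections are arranged in the following way.
In \S\ref{s:notation} we fix notation and define the classes $Z(m,\mu)$.
In \S\ref{s:enlarge} we represent them by a family of cocycles on a larger space.
In \S\ref{s:building} we compute the homology of a subcomplex of a Tits building,
and in \S\ref{s:sign} we use it to express the cocycles by sign functions.
In \S\ref{s:theta} we recall the theta series of these sign functions.
In \S\ref{s:jacobi} we prove the congruence with Jacobi forms.
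The theorems and corollaries above are proved in \S\ref{s:proof}.

\section{Notation and definitions}\label{s:notation}

We write $(x,y):=Q(x+y)-Q(x)-Q(y)$, $L_\Q:=L\otimes\Q$ and $L_\R:=L\otimes\R$.
The upper half plane is denoted by $\HH$. We put $e(x):=e^{2\pi\sqrt{-1}x}$, and
$q:=e(\tau)$, $\zeta:=e(z)$ for $\tau\in\HH$, $z\in\C$.
The symbol $S_*(X)$ denotes the singular chain complex of a space $X$.
Homology has integer coefficients unless others are indicated.
All statements of \S\ref{s:intro} pass to subgroups by restriction, so from now on
we take $\Gamma=\Gamma_L$.

\subsection{Weil representation}\label{ss:weil}
The metaplectic group $\mathrm{Mp}_2(\Z)$, with its usual generators $T$ and $S$, acts on
$\C[L'/L]=\bigoplus_\mu\C\ee_\mu$ by
\[
 \rho_L(T)\ee_\mu=e(Q(\mu))\ee_\mu,\qquad
 \rho_L(S)\ee_\mu=\frac{e((s-r)/8)}{\sqrt N}\sum_{\nu}e(-(\mu,\nu))\ee_\nu .
\]
This representation is unitary and has finite image.
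For $\gamma\in\mathrm{Mp}_2(\Z)$ we write $(c,d)$ for its lower row.
A weakly holomorphic form of weight $\kappa$ for $\rho_L$ is a holomorphic function $g$ on $\HH$,
meromorphic at $\infty$, such that $g(\gamma\tau)=(c\tau+d)^\kappa\rho_L(\gamma)g(\tau)$.
We have $\overline\rho_L=\rho_{L(-1)}$.
The action of $S^2$ shows that
\begin{equation}\label{eq:sym}
 c_g(m,-\mu)=(-1)^s c_g(m,\mu)
\end{equation}
both in weight $k$ for $\rho_L$ and in weight $2-k$ for $\overline\rho_L$.

We quote two results.
By McGraw~\cite[Theorem 5.6]{Mc}, every space of holomorphic forms for $\rho_L$ or
$\overline\rho_L$ has a basis with integer coefficients.
By Borcherds~\cite[Theorem 3.1]{Bo99}, a finite family $\{c(-m,\mu)\}_{m\geq0,\,\mu}$ with the
symmetry \eqref{eq:sym} is the family of non-positive coefficients of a weakly holomorphic
form of weight $2-k$ for $\overline\rho_L$ if and only if
$\sum c(-m,\mu)c_g(m,\mu)=0$ for all holomorphic $g$ of weight $k$ for $\rho_L$.

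\subsection{Special cycles}\label{ss:cycles}
Let $E\Gamma$ be a contractible CW complex on which $\Gamma$ acts freely and cellularly.
We put $X_0:=E\Gamma\times D$. The $\Gamma$-invariant singular cochains on $X_0$ compute
$H^*(\Gamma,\Z)$.
Let $\mathcal E_0$ be the vector bundle on $X_0$ whose fibre over a plane $P\in D$ is the dual
space $P^*$. We fix an orientation of $\mathcal E_0$. It is preserved by $\Gamma$.

By a \textit{Thom cocycle} we mean the pull-back $U$ of a singular cocycle which represents the Thom
class of the quotient bundle over $\Gamma\backslash X_0$. Thus $U$ is a $\Gamma$-invariant
$s$-cocycle on the total space, and it vanishes on every simplex which misses the zero section.
A vector $x\in L_\R$ gives the section $\sigma_x(P):=(x,\cdot)|_P$.

\begin{df}\label{df:Z}
For $\mu\in L'/L$ and $m\in Q(\mu)+\Z$, we denote by $Z(m,\mu)\in H^s(\Gamma,\Z)$ the class of the
invariant cocycle
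\[
 \sum_{x\in\mu+L,\ Q(x)=m}\sigma_x^*U .
\]
\end{df}

The sum is finite on each simplex (see Lemma~\ref{lem:finite}), and its class does not depend on $U$.
If $Q(x)>0$, then $\sigma_x$ vanishes transversally along $\{P\in D\,|\,P\perp x\}$.
Hence the restriction of $Z(m,\mu)$ to a torsion-free subgroup is Poincar\'e dual to the cycle
of Kudla and Millson.
If $x\neq0$ and $Q(x)\leq0$, then $\sigma_x$ has no zero, because $P^\perp$ is positive definite.
Hence $Z(m,\mu)=0$ for $m\leq0$, except that $Z(0,0)$ is the Euler class of $\mathcal E_0$.
Since $-1$ acts on the Thom class by $(-1)^s$, we have
\begin{equation}\label{eq:symZ}
 Z(m,-\mu)=(-1)^sZ(m,\mu).
\end{equation}

\subsection{Theta blocks}\label{ss:blocks}
We put
\begin{align}\label{eq:triple}
 \vartheta(\tau,z)&:=\sum_{l\in\frac12+\Z}(-1)^{l-\frac12}q^{l^2/2}\zeta^l\\
 &=q^{1/8}\zeta^{1/2}\prod_{j\geq1}(1-q^j)(1-q^j\zeta)(1-q^{j-1}\zeta^{-1}).\notag
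\end{align}
It has simple zeros along $z\in\Z\tau+\Z$ and no others.
In this article a \textit{theta block} means a product $\prod_i\vartheta(\tau,h_iz)$, where
the $h_i$ are non-zero even integers and the number of factors is divisible by $8$.
Its Fourier expansion belongs to $\Z[\zeta^{\pm1}][[q]]$.

Let $n:=8s$. We give $\Q^n$ the form $Q(y)=\frac12\sum y_i^2$.
Let $\Lambda_0$ be the lattice of vectors in $\Z^n$ with even coordinate sum.
For $\lambda\in(\frac12+\Z)^n$ we put $\epsilon(\lambda):=(-1)^{\sum(\lambda_i-\frac12)}$. Then
\[
 \Lambda^\pm:=\Lambda_0\cup\{\lambda\in(\tfrac12+\Z)^n\,|\,\epsilon(\lambda)=\pm1\}
\]
are even unimodular lattices. For $u\in\C^n$ we have
\begin{equation}\label{eq:difference}
 \Bigl(\sum_{\lambda\in\Lambda^+}-\sum_{\lambda\in\Lambda^-}\Bigr)q^{Q(\lambda)}e((\lambda,u))
 =\prod_{i=1}^n\vartheta(\tau,u_i).
\end{equation}

\section{Enlargement of the symmetric space}\label{s:enlarge}

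In this section we obtain many cocycles which represent the same class $Z(m,\mu)$.

Let $V:=L_\Q\oplus\Q^n$ be the orthogonal sum, of signature $(r+n,s)$.
The group $\Gamma$ acts on $V$, trivially on $\Q^n$.
Let $\widetilde D$ be the set of graphs $\Pi\subset V_\R$ of linear maps $\varphi:P\to\R^n$
with $P\in D$. It is a vector bundle over $D$, and $D$ is its zero section.
We put $X:=E\Gamma\times\widetilde D$. The dual spaces $\Pi^*$ form an oriented bundle on $X$ which
extends $\mathcal E_0$, and we now denote by $U$ a Thom cocycle of this bundle.
For $w\in V_\R$ we put
\[
 \sigma_w(\Pi):=(w,\cdot)|_\Pi,\qquad U_w:=\sigma_w^*U .
\]

\begin{lemma}\label{lem:finite}
Let $K\subset\widetilde D$ be compact, and let $m\in\Q$ and $y\in\R^n$.
There are only finitely many $x\in L'$ with $Q(x)=m$ such that $\sigma_{x+y}$ has a zero on $K$.
\end{lemma}

\begin{proof}
Suppose that $\sigma_{x+y}$ vanishes at a point of $K$, which is the graph of $\varphi:P\to\R^n$.
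Then $(x,v)=-(y,\varphi(v))$ for all $v\in P$. Hence the orthogonal projection $x_P$ of $x$ to $P$
is bounded in terms of $K$ and $y$. So the value at $x$ of the positive definite form
$Q(x)-2Q(x_P)$ is bounded. These forms vary in a compact set, and therefore $x$ is bounded.
\end{proof}

\begin{lemma}\label{lem:shift}
For every $y\in\R^n$ the sum
\[
 \omega_y(m,\mu):=\sum_{x\in\mu+L,\ Q(x)=m}U_{x+y}
\]
is a $\Gamma$-invariant cocycle on $X$, and its class is $Z(m,\mu)$.
\end{lemma}

\begin{proof}
The sum is finite on each simplex by Lemma~\ref{lem:finite}. It is invariant because $\Gamma$ fixes
$y$ and $\mu$. The inclusion $X_0\subset X$ is an equivariant homotopy equivalence, and
$\sigma_{x+y}=\sigma_x$ on $X_0$.
\end{proof}

\section{Isotropic subspaces and apartments}\label{s:building}

Let $\T$ be the partially ordered set of non-zero totally isotropic subspaces $I\subset V$
such that $I\cap L_\Q=0$. We regard $\T$ as a simplicial complex whose simplices are flags.
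The group $\Gamma$ acts on $\T$.
The elements of $\T$ are exactly the graphs of linear maps $\varphi:P\to\Q^n$,
where $P\neq0$ is a negative definite subspace of $L_\Q$ and $Q(\varphi(v))=-Q(v)$.

\begin{df}
A frame is a system $A=(a_1,\dots,a_s,b_1,\dots,b_s)$ of vectors in $V$ such that
$(a_i,a_j)=(b_i,b_j)=0$ for all $i,j$, $(a_i,b_j)=0$ for $i\neq j$, $(a_i,b_i)>0$,
and such that the span of these $2s$ vectors meets $L_\Q$ only in $0$.
\end{df}

The non-empty subsets of a frame $A$ which contain no pair $\{a_i,b_i\}$ span elements of $\T$.
They form a subcomplex $\T_A$, the \textit{apartment} of $A$, which is a sphere of dimension $s-1$.
The following is a variant of the Solomon--Tits theorem.

\begin{prop}\label{prop:building}
The reduced homology $\widetilde H_j(\T)$ vanishes for $-1\leq j\leq s-2$.
The group $\widetilde H_{s-1}(\T)$ is generated by the fundamental classes of the apartments $\T_A$.
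\end{prop}

\begin{proof}
A positive definite rational quadratic space of dimension at least $4$ represents every positive
rational number, and we have $n\geq2s+3$. Therefore any map $\varphi$ as above extends to a negative
definite subspace $P\subset L_\Q$ of dimension $s$. Moreover there is a second map
$\varphi':P\to\Q^n$ of the same kind whose image is orthogonal to $\varphi(P)$.
In particular $V$ has Witt index $s$, and $\T$ is not empty.

Let $\Delta$ be the spherical building of all non-zero totally isotropic subspaces of $V$.
We have shown that each simplex of $\T$ lies in a chamber of $\Delta$ which belongs to $\T$.
So a given cycle of $\T$ is supported on finitely many distinct chambers $F_1,\dots,F_h$ of $\T$.
Let $I_i$ be the largest member of the flag $F_i$.

We choose a chamber $F$ of $\Delta$, with largest member $I$, such that for every $i$
\begin{itemize}
\item[(a)] $F$ is opposite to $F_i$, and
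\item[(b)] the projection $I_i\oplus I\to\Q^n$ is injective.
\end{itemize}
This is possible for the following reason. Since $\dim V>2s$, the variety of isotropic flags of
dimensions $1,\dots,s$ is homogeneous under $\mathrm{SO}(V)$. It is irreducible, and its rational
points are Zariski dense because its big cell is an affine space over $\Q$.
Each of the conditions is Zariski open. Condition (a) is non-empty, and the map $\varphi'$ shows
that (b) is non-empty.

The apartment of $\Delta$ which contains $F_i$ and $F$ is given by dual bases of $I_i$ and $I$.
By (b) these form a frame $A_i$. Let $Y:=\bigcup_i\T_{A_i}\subset\T$.
Let $o$ and $o_i$ be the barycentres of $F$ and $F_i$. We claim that
$Y^\circ:=Y\setminus\{o_1,\dots,o_h\}$ is contractible. If $s=1$, it is a point.
If $s\geq2$, then $\Delta$ is a CAT(1) space in which the apartments are isometrically embedded unit
spheres. Points at distance less than $\pi$ are joined by a unique geodesic, which depends
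continuously on them (\cite[Part II, Theorem 10A.4 and Proposition 1.4]{BH}).
The only point of $\T_{A_i}$ at distance $\pi$ from $o$ is $o_i$.
So $Y^\circ$ contracts to $o$ along geodesics, each of which stays in one of the $\T_{A_i}$.

By excision $\widetilde H_j(Y)=H_j(Y,Y^\circ)=\bigoplus_iH_j(F_i,\partial F_i)$.
This group vanishes for $j\neq s-1$. For $j=s-1$ the classes of the $\T_{A_i}$ form a basis, because
$F_i$ is the only chamber of $\T_{A_i}$ opposite to $F$.
As the given cycle lies in $Y$, the proposition follows.
\end{proof}

\section{Special cycles and sign functions}\label{s:sign}

For a frame $A$ and $w\in V_\R$ we put
\[
 \chi_A(w):=\prod_{i=1}^s\frac{\sgn(w,a_i)+\sgn(w,b_i)}{2}.
\]
For $t$ in the cube $\square:=[0,1]^s$, let $\Pi_A(t)$ be the real span of the vectors
$t_ia_i-(1-t_i)b_i$ $(1\leq i\leq s)$. It is negative semi-definite of dimension $s$, and it meets
$L_\R$ only in $0$. If $x+y\in\Pi_A(t)$ is non-zero, with $x\in L_\R$ and $y\in\R^n$, then $y\neq0$ and
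$Q(x)\leq-Q(y)<0$. Hence $\Pi_A(t)\in\widetilde D$.
After fixing a point of $E\Gamma$ we obtain a continuous map $\iota_A:\square\to X$.

\begin{lemma}\label{lem:cube}
Let $\kappa\in S_s(\square)$ be a chain whose boundary lies in $\partial\square$.
There is an integer $d$ such that $U_w(\iota_{A*}\kappa)=d\,\chi_A(w)$ for every $w\in V_\R$ which is
orthogonal to no vector of $A$. If $\chi_A(w)\neq0$ for such $w$, then $\sigma_w$ has a zero on
$\iota_A(\square)$.
\end{lemma}

\begin{proof}
The spanning vectors of $\Pi_A(t)$ trivialize the bundle over $\square$. In this trivialization the
$i$-th component of $\sigma_w$ is $t_i(w,a_i)-(1-t_i)(w,b_i)$. There is no zero on $\partial\square$.
There is a zero inside if and only if $(w,a_i)$ and $(w,b_i)$ have the same sign for all $i$.
It is then unique and non-degenerate, and its local degree is $\chi_A(w)$.
So we can take for $d$ the class of $\kappa$ in $H_s(\square,\partial\square)=\Z$,
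multiplied by the sign which compares the trivialization with the fixed orientation.
\end{proof}

\begin{prop}\label{prop:sign}
There is a $\Gamma$-equivariant chain map $\beta:S_*(X)\to S_*(X)$, equivariantly homotopic to the
identity, with the following property. For every $\mathfrak c\in S_s(X)$ there are frames
$A_1,\dots,A_h$, integers $d_1,\dots,d_h$, and a finite set $\Sigma\subset V\setminus L_\Q$ containing
the vectors of these frames, such that
\[
 U_w(\beta\mathfrak c)=\sum_{\nu=1}^hd_\nu\,\chi_{A_\nu}(w)
\]
for every $w\in V_\R$ which is orthogonal to no vector of $\Sigma$.
\end{prop}

\begin{proof}
For $I\in\T$ we put $X_I:=E\Gamma\times\{\Pi\in\widetilde D\,|\,\Pi\supset I\}$.
If $I$ is a graph over $P\subset L_\Q$, then the second factor is a bundle of affine spaces over the
symmetric space of $P^\perp\subset L_\R$. Hence $X_I$ is contractible.
We have $X_{I'}\subset X_I$ for $I\subset I'$.
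Let $C_*(\T)$ be the simplicial chain complex, and let $\max\alpha$ denote the largest member of a flag
$\alpha$. Then
\[
 \B:=\bigoplus_{\alpha}\alpha\otimes S_*(X_{\max\alpha})\ \subset\ C_*(\T)\otimes S_*(X)
\]
is a $\Gamma$-stable subcomplex. The augmentations of the two factors give equivariant chain maps
$\pi_1:\B\to C_*(\T)$ and $\pi_2:\B\to S_*(X)$.
Filtering by $\dim\alpha$ and using the contractibility of the $X_I$, we see that $\pi_1$ induces an
isomorphism on homology.

By Proposition~\ref{prop:building} the augmented complex $\B$ is exact in degrees $\leq s-2$.
Since $S_*(X)$ is a free resolution of $\Z$ over $\Z[\Gamma]$, there is an equivariant,
augmentation-preserving chain map $\beta':S_j(X)\to\B_j$ in degrees $j\leq s-1$.
As $X$ is contractible, $\pi_2\beta'$ extends to an equivariant chain map $\beta$ in all degrees.
It is equivariantly homotopic to the identity by the comparison theorem for resolutions.

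Let $A$ be a frame. For $I\in\T_A$ let $\square_I$ be the face of $\square$ on which $t_i=1$ if $a_i\in I$
and $t_i=0$ if $b_i\in I$. Then $\square_I\subset\partial\square$ and $\iota_A(\square_I)\subset X_I$.
So $\iota_A$ induces a chain map
\[
 \iota_{A*}:\B_A:=\bigoplus_{\alpha\subset\T_A}\alpha\otimes S_*(\square_{\max\alpha})\longrightarrow\B .
\]
The faces are contractible, so $\B_A$ has a reduced $(s-1)$-cycle $\xi_A$ whose image under $\pi_1$ is the
fundamental class of $\T_A$. Its image under $\pi_2$ is a reduced cycle on $\partial\square$,
which we write as $\partial\kappa_A$ with $\kappa_A\in S_s(\square)$.

Now let $\mathfrak c\in S_s(X)$. Then $\beta'(\partial\mathfrak c)$ is a reduced $(s-1)$-cycle of $\B$.
By Proposition~\ref{prop:building} we can write
\[
 \beta'(\partial\mathfrak c)=\sum_\nu n_\nu\,\iota_{A_\nu*}\xi_{A_\nu}+\partial\xi
\]
with frames $A_\nu$, integers $n_\nu$ and $\xi\in\B_s$. Applying $\pi_2$, we find that
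\[
 \beta\mathfrak c-\sum_\nu n_\nu\,\iota_{A_\nu*}\kappa_{A_\nu}-\pi_2\xi
\]
is an $s$-cycle of $X$. It is a boundary, so every cocycle $U_w$ vanishes on it.

The chain $\pi_2\xi$ is supported on finitely many $X_I$. We choose one non-zero vector in each of these
$I$, and we let $\Sigma$ consist of these vectors and the vectors of the $A_\nu$.
If $w$ is orthogonal to no vector of $\Sigma$, then $\sigma_w$ has no zero on these $X_I$, and
$U_w(\pi_2\xi)=0$. The formula now follows from Lemma~\ref{lem:cube}.
\end{proof}

\section{Theta series of frames}\label{s:theta}

Let $W\subset V$ be an even lattice of full rank, and let $A$ be a frame whose vectors lie in $W$.
For $\tau\in\HH$ and $u\in V_\C$ we put $y:=\im u/\im\tau$.
If none of the numbers $(y,a_i)$, $(y,b_i)$ is an integer, we define
\[
 \Theta_A^W(\tau,u):=\sum_{w\in W'}\chi_A(w+y)\,q^{Q(w)}e((w,u))\,\ee_{w+W}.
\]
The next lemma is essentially known (cf.~\cite{GZ,Zw,Ra}).

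\begin{lemma}\label{lem:theta}
The series converges absolutely and is the restriction of a meromorphic function on $\HH\times V_\C$.
This function becomes holomorphic after multiplication by
$\prod_i\vartheta(\tau,(u,a_i))\,\vartheta(\tau,(u,b_i))$.
For $\lambda,\lambda'\in W$ and $\gamma\in\mathrm{Mp}_2(\Z)$ we have
\begin{align*}
 \Theta_A^W(\tau,u+\lambda\tau+\lambda')&=e(-Q(\lambda)\tau-(\lambda,u))\,\Theta_A^W(\tau,u),\\
 \Theta_A^W\Bigl(\gamma\tau,\frac{u}{c\tau+d}\Bigr)
 &=(c\tau+d)^{k+\frac n2}\,e\Bigl(\frac{c\,Q(u)}{c\tau+d}\Bigr)\rho_W(\gamma)\,\Theta_A^W(\tau,u).
\end{align*}
\end{lemma}

\begin{proof}
We first consider the analogous series for one lattice $H=\Z a_i+\Z b_i$. Let $h=(a_i,b_i)$.
For $w_0\in H'$ we put $z_1=(u+\tau w_0,a_i)$ and $z_2=(u+\tau w_0,b_i)$.
The sum over $w_0+H$ equals $q^{Q(w_0)}e((w_0,u))\,F(h\tau,z_1,z_2)$, where
\[
 F(\tau,z_1,z_2):=\sum_{j_1,j_2\in\Z}
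 \frac{\sgn\bigl(j_2+\frac{\im z_1}{\im\tau}\bigr)+\sgn\bigl(j_1+\frac{\im z_2}{\im\tau}\bigr)}{2}\,
 q^{j_1j_2}e(j_1z_1+j_2z_2).
\]
This is Kronecker's series (cf.~\cite[\S3]{Za}). It converges absolutely when
$\im z_1/\im\tau$ and $\im z_2/\im\tau$ are not integers, and
\[
 F(\tau,z_1,z_2)=-\frac{\eta(\tau)^3\,\vartheta(\tau,z_1+z_2)}{\vartheta(\tau,z_1)\,\vartheta(\tau,z_2)},
\]
where $\eta$ is the Dedekind eta function.
So the series for $H$ is meromorphic, with at most simple poles along $(u,a_i)\in\Z\tau+\Z$ and
$(u,b_i)\in\Z\tau+\Z$. It satisfies the second transformation law with weight $1$ and representation
$\rho_H$. This is \cite[Proposition 2.7]{Zw} for the two isotropic vectors $a_i$ and $-b_i$.

Let $W_1$ be the lattice of vectors of $W$ orthogonal to $A$. It is positive definite.
We put $W_0:=W_1\oplus\bigoplus_i(\Z a_i+\Z b_i)$, which has finite index in $W$.
The series for $W_0$ is the tensor product of $s$ series of the above kind and of the ordinary Jacobi
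theta series of $W_1$. So the assertions on convergence, poles and $\mathrm{Mp}_2(\Z)$ hold for $W_0$.

The component $\mu$ of $\Theta_A^W$ is the sum of the components $\nu\in(\mu+W)/W_0$ of $\Theta_A^{W_0}$.
This operation intertwines $\rho_{W_0}$ and $\rho_W$. For $T$ this is clear. For $S$ it holds because
$|W_0'/W_0|=[W:W_0]^2|W'/W|$, while $\sum_\nu e(-(\nu,\nu'))$ equals $[W:W_0]\,e(-(\mu,\nu'))$ if
$\nu'\in W'$ and $0$ otherwise.
Finally, the first transformation law follows by replacing $w$ with $w-\lambda$.
\end{proof}

\section{Congruence with Jacobi forms}\label{s:jacobi}

Let $M$ be any positive integer and let $C\in H_s(\Gamma,\Z/M\Z)$. We put
\[
 \theta_C:=\sum_{\mu\in L'/L}\ \sum_{m\geq0}\langle Z(m,\mu),C\rangle\,q^m\ee_\mu ,
\]
which is a formal series with coefficients in $\Z/M\Z$.

\begin{prop}\label{prop:jacobi}
There exist a theta block $\psi$ and a holomorphic function $\phi:\HH\times\C\to\C[L'/L]$ with the
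following properties.
\begin{enumerate}
\item The quotient $G:=\phi/\psi$ is invariant under $z\mapsto z+1$ and $z\mapsto z+\tau$, and
\[
 G\Bigl(\gamma\tau,\frac{z}{c\tau+d}\Bigr)=(c\tau+d)^k\rho_L(\gamma)\,G(\tau,z)
 \qquad(\gamma\in\mathrm{Mp}_2(\Z)).
\]
\item The components of $\phi$ have Fourier expansions in $\Z[\zeta^{\pm1}][[q^{1/2N}]]$ which converge
absolutely on $\HH\times\C$.
\item We have $\phi\equiv\theta_C\,\psi \pmod M$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathfrak c\in S_s(X)$ be a chain whose image in $S_s(\Gamma\backslash X)\otimes\Z/M\Z$ is a cycle
representing $C$. We take $A_\nu$, $d_\nu$ and $\Sigma$ from Proposition~\ref{prop:sign}.
Multiplying the vectors by positive integers, we may assume $\Sigma\subset L\oplus\Lambda_0$.
Each vector of $\Sigma$ has a non-zero component in $\Q^n$. So there is $v\in2\Z^n$ such that all the
coordinates $v_i$ and all the integers $(v,a)$, $a\in\Sigma$, are non-zero.
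Let $B>0$ be a common multiple of these numbers.

Let $0<t<1/B$, $x\in L'$ and $\lambda\in\Lambda^\pm$. For $a\in\Sigma$ we have $(x+\lambda,a)\in\Z$ and
$0<|(tv,a)|<1$. Hence $(x+\lambda+tv,a)$ is non-zero, and its sign does not depend on $t$.
By Lemma~\ref{lem:shift} the value of $\omega_{\lambda+tv}(m,\mu)$ on $\beta\mathfrak c$ is congruent to
$\langle Z(m,\mu),C\rangle$. So Proposition~\ref{prop:sign} gives
\begin{equation}\label{eq:key}
 \sum_\nu d_\nu\sum_{x\in\mu+L,\ Q(x)=m}\chi_{A_\nu}(x+\lambda+tv)
 \equiv\langle Z(m,\mu),C\rangle\pmod M
\end{equation}
for all $\lambda$, $\mu$ and $m$, including $m<0$.
The inner sums are finite by Lemmas~\ref{lem:finite} and~\ref{lem:cube}.
The point is that the right hand side does not depend on $\lambda$.

We put $W^\pm:=L\oplus\Lambda^\pm$. Since $\Lambda^\pm$ is unimodular of rank divisible by $8$, we have
$\rho_{W^\pm}=\rho_L$. We define
\begin{gather*}
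 \Phi(\tau,z):=\sum_\nu d_\nu\bigl(\Theta_{A_\nu}^{W^+}-\Theta_{A_\nu}^{W^-}\bigr)(\tau,zv),\qquad
 \Psi(\tau,z):=\prod_{i=1}^n\vartheta(\tau,v_iz),\\
 \phi:=\vartheta(\tau,Bz)^n\,\Phi,\qquad\psi:=\vartheta(\tau,Bz)^n\,\Psi .
\end{gather*}
The quotient $\vartheta(\tau,Bz)/\vartheta(\tau,hz)$ is holomorphic for every divisor $h$ of $B$, and
$n\geq2s$. So $\phi$ is holomorphic by Lemma~\ref{lem:theta}.
By \eqref{eq:difference} the function $\Psi$ is a Jacobi form of weight $n/2$ and index $Q(v)$ for
$\mathrm{SL}_2(\Z)$. As $v\in W^\pm$, property (1) follows from Lemma~\ref{lem:theta}.

We now expand $\Phi$ in the region $0<\im z<\im\tau/B$. The terms with $\lambda\in\Lambda_0$ cancel,
and the component $\mu$ is
\begin{equation}\label{eq:expansion}
 \sum_{\lambda\in(\frac12+\Z)^n}\epsilon(\lambda)\,q^{Q(\lambda)}\zeta^{(\lambda,v)}
 \sum_\nu d_\nu\sum_{x\in\mu+L}\chi_{A_\nu}(x+\lambda+tv)\,q^{Q(x)} .
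\end{equation}
Suppose that $\chi_{A_\nu}(w)\neq0$ for $w=x+\lambda+tv$. Then the projection of $w$ to each plane
$\R a_i+\R b_i$ of the frame has positive norm. The orthogonal complement of these planes is positive
definite, so $Q(w)>0$. Letting $t\to0$ we get $Q(x+\lambda)\geq0$.
Moreover each series $\Theta_{A_\nu}^{W^\pm}$ converges absolutely in a region where $|\zeta|<1$, and the
values of $\chi_{A_\nu}$ which occur are $0$ and $\pm1$. So only finitely many non-zero terms have a given
exponent of $q$ and an exponent of $\zeta$ below a given bound.
Thus \eqref{eq:expansion} belongs to the ring $\Z((\zeta))[[q^{1/2N}]]$, and it can be reduced modulo $M$
term by term. By \eqref{eq:key} and \eqref{eq:difference} we obtain $\Phi\equiv\theta_C\Psi$ in this ring,
and hence $\phi\equiv\theta_C\psi$.

Finally, $\phi$ is holomorphic on $\HH\times\C$ and periodic in both variables. So the Fourier expansion
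just computed converges absolutely everywhere. The coefficient of each power of $q$ is then a series
in $\zeta$ with integer coefficients which converges on $\C^\times$, and so it is a Laurent polynomial.
This proves (2) and (3).
\end{proof}

\section{Proof of main theorems}\label{s:proof}

We first show that a congruence of the above kind in weight $2$ controls the constant term.

\begin{lemma}\label{lem:residue}
Let $\psi$ be a theta block, and let $\phi\in\Z[\zeta^{\pm1}]((q))$ converge absolutely on $\HH\times\C$.
We assume that $G:=\phi/\psi$ is invariant under $z\mapsto z+1$ and $z\mapsto z+\tau$, and that
$G(\gamma\tau,z/(c\tau+d))=(c\tau+d)^2G(\tau,z)$ for $\gamma\in\mathrm{SL}_2(\Z)$.
If $g=\sum g_jq^j\in\Z((q))$ satisfies $\phi\equiv g\psi\pmod M$, then $12g_0\equiv0\pmod M$.
\end{lemma}

\begin{proof}
We write $\psi=\prod\vartheta(\tau,h_iz)$. Let $p$ be a prime which does not divide $2M\prod h_i$, and
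put $R:=\Z[e(1/p),1/p]$.
For $j=(j_1,j_2)\neq(0,0)$ with $0\leq j_1,j_2<p$, we substitute $z_j:=(j_1\tau+j_2)/p$ for $z$.
The series $\phi$ and $\psi$ have integer coefficients and converge absolutely at $z_j$. So only finitely
many of their terms give powers of $q$ below any bound. Hence the substitution gives elements of
$R((q^{1/p}))$ and preserves the congruence $\phi\equiv g\psi$.

By \eqref{eq:triple}, $\psi(\tau,z_j)$ is a monomial with unit coefficient times a product of factors
$1-\varepsilon q^l$, where $\varepsilon^p=1$ and $l\in\frac1p\Z$. Only finitely many of them have
$l\leq0$. The case $l=0$ occurs only if $j_1=0$, and then $\varepsilon\neq1$, so that $1-\varepsilon$ is a
unit of $R$. Therefore $\psi(\tau,z_j)$ is a unit of $R((q^{1/p}))$. It also has no zero on $\HH$.
So $G(\tau,z_j)$ is holomorphic on $\HH$, and
\[
 G(\tau,z_j)\equiv g\pmod{M R((q^{1/p}))}.
\]

Taking $\gamma=-1$ we see that $G$ is even in $z$. We sum over the non-zero classes $j\in(\Z/p\Z)^2$ up to
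sign. These are permuted by $\mathrm{SL}_2(\Z)$, so
\[
 \sum_{j\bmod\pm1}G(\tau,z_j)
\]
is a weakly holomorphic modular form of weight $2$ for $\mathrm{SL}_2(\Z)$. Its constant term vanishes by the
residue theorem. Hence
\[
 \frac{p^2-1}{2}\,g_0\in MR\cap\Z=M\Z .
\]
By Dirichlet's theorem we can take $p\equiv3\pmod8$, $p\equiv2\pmod9$, and $p\equiv2\pmod\ell$ for all
primes $\ell\geq5$ dividing $M$. Then the greatest common divisor of $(p^2-1)/2$ and $M$ divides $12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $M\geq1$ and $C\in H_s(\Gamma,\Z/M\Z)$. We take $\phi$ and $\psi$ from
Proposition~\ref{prop:jacobi}. Let $g\in\Z((q))$ be a lift of $\sum_\mu f_\mu\theta_{C,\mu}$, where the
subscript $\mu$ denotes the component. Then $g_0\equiv\langle Z(f),C\rangle\pmod M$.
Since $\rho_L$ is unitary, $\sum_\mu f_\mu\phi_\mu$ satisfies the assumptions of Lemma~\ref{lem:residue}.
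Therefore $\langle12Z(f),C\rangle=0$.

The ring $\Z/M\Z$ is self-injective, so
$H^s(\Gamma,\Z/M\Z)=\Hom(H_s(\Gamma,\Z/M\Z),\Z/M\Z)$.
Thus $12Z(f)$ vanishes in $H^s(\Gamma,\Z/M\Z)$, which means that it is divisible by $M$ in
$H^s(\Gamma,\Z)$. This holds for every $M$. The cohomology groups of the arithmetic group $\Gamma$ are
finitely generated (\cite[\S11]{BS}), and hence $12Z(f)=0$.

To see that $12$ is optimal, let $L$ be the lattice of integral $2\times2$ matrices with $Q=\det$.
Then $k=2$ and we can take $f=1$, so that $Z(f)$ is the Euler class.
The group $\mathrm{SL}_2(\Z)$ embeds in $\Gamma$ by left multiplication.
The group $\mathrm{SO}(2)$ preserves the negative plane of symmetric matrices of trace $0$ and acts on it
faithfully by rotations. Hence a cyclic subgroup of order $h$ of $\mathrm{SL}_2(\Z)$ acts faithfully by
rotations on some negative plane, and the restriction of the Euler class to this subgroup has order $h$.
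Since $h=4$ and $h=6$ occur, the order of $Z(f)$ is $12$.
\end{proof}

For Theorem~\ref{th:series} we need a vector-valued form of Sturm's bound~\cite{St}.

\begin{lemma}\label{lem:sturm}
Let $\ell\nmid N$ be a prime. Let $g$ be a weakly holomorphic form of weight $\kappa\in\frac12\Z$ for
$\rho_L$ or $\overline\rho_L$, with $\ell$-integral rational coefficients.
If $c_g(m,\mu)\equiv0\pmod\ell$ for all $m\leq\kappa/12$ and all $\mu$, then $g\equiv0\pmod\ell$.
\end{lemma}

\begin{proof}
Let $\rho$ be the representation, and fix a prime $\mathfrak l$ of $\overline\Q$ above $\ell$.
The formulas of \S\ref{ss:weil} show that all $\rho(\gamma)$ have $\mathfrak l$-integral entries.
For fixed $\mu$, the finitely many functions $(\rho(\gamma)g)_\mu^{24}\,\eta^{-48\kappa}$ are permuted by
$\mathrm{SL}_2(\Z)$. Their expansions are $\mathfrak l$-integral, and modulo $\mathfrak l$ they contain only
positive powers of $q$. Their elementary symmetric functions of positive degree are polynomials in the
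$j$-invariant with the same two properties, so they vanish modulo $\mathfrak l$.
Hence a power of $g_\mu^{24}\eta^{-48\kappa}$ vanishes modulo $\mathfrak l$, and so does $g_\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:series} and Corollary~\ref{cor:modM}]
We put $R:=\Z[1/N]$. Let $\mathcal P$ be the free $R$-module on the symbols $[m,\mu]$ with
$m\in Q(\mu)+\Z$ and $m\geq0$. Sending $[m,\mu]$ to $g\mapsto c_g(m,\mu)$, we get a map
$\mathcal P\to\Hom(\M_k,R)$. It is surjective modulo every prime $\ell\nmid N$, because a form in $\M_k$
whose coefficients are all divisible by $\ell$ lies in $\ell\M_k$. Hence it is surjective.
Let $\mathcal K$ be its kernel. Let $Z:\mathcal P\to H^s(\Gamma,R)$ be given by $[m,\mu]\mapsto Z(m,\mu)$.
Since $\M_k$ is free of finite rank, Theorem~\ref{th:series} is equivalent to $24Z(\mathcal K)=0$.

We put $[m,\mu]^*:=(-1)^s[m,-\mu]$. Let $\xi\in\mathcal K$. By \eqref{eq:sym} the element $\xi+\xi^*$ lies in
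$\mathcal K$. By the two results quoted in \S\ref{ss:weil}, we have
$\xi+\xi^*=\sum c_f(-m,\mu)[m,\mu]$ for a weakly holomorphic form $f$ of weight $2-k$ for
$\overline\rho_L$. Multiplying by a power of $\eta^{24}$ and using McGraw's theorem again, we see that such
forms are spanned by forms with integer coefficients. So we can take $f$ to be a rational linear
combination of these.

Suppose that a prime $\ell\nmid N$ occurs in the denominators of $f$. Let $j\geq1$ be minimal such that
$\ell^jf$ is $\ell$-integral. The coefficients of $\ell^jf$ with $m\leq0$ are divisible by $\ell$, and
$2-k<0$. So Lemma~\ref{lem:sturm} contradicts the minimality of $j$.
Hence $N^if$ has integer coefficients for some $i$. By \eqref{eq:symZ} and Theorem~\ref{th:main} we get
$24Z(\xi)=12Z(\xi+\xi^*)=0$. This proves Theorem~\ref{th:series}.

After inverting $6$, the map $Z$ itself factors through $\Hom(\M_k,\Z[1/6N])$.
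By Lemma~\ref{lem:sturm} the symbols $[m,\mu]$ with $m\leq k/12$ generate this module modulo every prime
$\ell\nmid6N$, so they generate it. Both parts of Corollary~\ref{cor:modM} follow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:borcherds}]
For $s=2$ the space $D$ is Hermitian. With a suitable orientation, $\mathcal E_0$ is the dual of the line
bundle $\mathcal L$ of modular forms of weight $1$, and the sections $\sigma_x$ are holomorphic.
So $Z(0,0)=-c_1(\mathcal L)$, and $Z(m,\mu)$ for $m>0$ is the equivariant class of a Heegner divisor.
By \cite[Theorem 13.3]{Bo98}, the Borcherds product of $2f$ has weight $c_f(0,0)$, a unitary character
$\chi$, and a divisor of class $\sum_{m>0,\,\mu}c_f(-m,\mu)Z(m,\mu)$.
Hence $Z(f)$ is, up to sign, the image of $\chi$ under the connecting map
$H^1(\Gamma,\R/\Z)\to H^2(\Gamma,\Z)$.
For $r\geq3$ the group $\Gamma$ has Kazhdan's property (T), so $H^1(\Gamma,\R)=0$ and this map is injective.
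Theorem~\ref{th:main} now gives $\chi^{12}=1$.
\end{proof}

\end{document}
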